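\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title{Ricci-flat and Einstein metrics on all open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hitchin and the hypo flow produce Ricci-flat metrics, usually incomplete, on products of a hypersurface with an interval. We show that, without a holonomy condition, incomplete Ricci-flat metrics are subject to no topological restriction at all. Every open manifold of dimension $n\geq 4$ carries a Ricci-flat metric and, more generally, an Einstein metric with any prescribed Einstein constant.

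This follows from an approximation theorem of Runge type for the Einstein equation. We also obtain that every Riemannian metric on a closed connected manifold of dimension at least four is a uniform limit of metrics which are Ricci-flat outside a single embedded ball of arbitrarily small volume. The proof combines an extension theorem for the Riemannian constraint equations with a method for attaching handles to Einstein manifolds.
\end{abstract}

\maketitle

\section{Introduction}
A basic problem in Riemannian geometry is to decide which manifolds carry a metric with $\Ric=\lambda g$, cf. \cite{Be}. The classical obstructions, such as the Hitchin--Thorpe inequality or the theorems of Myers and of Cheeger and Gromoll, need compactness or completeness. They leave undecided whether the differential equation itself restricts the topology. So one is led to ask which \emph{open} manifolds, i.e. connected non-compact manifolds without boundary, admit a not necessarily complete Einstein metric.

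A rich source of such metrics is the Cauchy problem. The Hitchin flow \cite{Hi} and the hypo flow \cite{CS} turn suitable real-analytic structures on a manifold $\Sigma$ into Ricci-flat metrics with special holonomy near $\Sigma\times\{0\}\subset\Sigma\times\bR$. Freibert \cite{Fr} obtained many explicit metrics with holonomy $\mathrm{SU}(4)$ from the left-invariant versions of these flows. For large classes of Lie groups, such metrics cannot be completed \cite{BCFG}. The Cauchy problem for general Einstein metrics is treated in \cite{Ko} and \cite{AMM}. In all these constructions, the manifold obtained is a tubular neighbourhood of a hypersurface.

Other topological types are reached by complex geometry, e.g. by the K\"ahler--Einstein metrics of Cheng and Yau \cite{CY} on Eliashberg's Stein domains \cite{El}, which have handles only up to the middle dimension. Moreover, by the theorem of Phillips \cite{Ph}, an Einstein metric can be pulled back to any open manifold whose tangent bundle is induced from that of the given example. For curvature \emph{inequalities}, there are general existence theorems due to Gromov \cite{Gr} and Lohkamp \cite{Lo}. These do not apply to the Einstein equation, whose solutions are real-analytic and cannot be modified locally. We are not aware of an earlier existence theorem for Einstein metrics on arbitrary open manifolds.

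In this paper, we prove that \emph{every open manifold of dimension $n\geq 4$ carries, for every $\lambda\in\bR$, a metric with $\Ric=\lambda g$} (Theorem \ref{th:existence}). The manifold need not be orientable or of finite topological type, and the metric can be chosen with restricted holonomy $\mathrm{SO}(n)$. We deduce this from Theorem \ref{th:Runge}, by which an Einstein metric without local Killing fields near a compact domain $A\subset M$ is a limit of Einstein metrics defined on all of $M$, provided that $M\setminus A$ has no relatively compact component. In particular, every compact connected manifold of dimension at least four with non-empty boundary carries Einstein metrics, so the moduli spaces studied by Anderson \cite{An} are never empty in these dimensions. Our metrics are in general incomplete, and for $\lambda\geq0$ this cannot be avoided.

The metrics are built handle by handle, as in the constructions of Stein structures and holomorphic maps in \cite{El} and \cite{FS}. After collecting the necessary facts on the Einstein operator in Section \ref{sec:prelim}, we treat in Section \ref{sec:constraints} a difficulty which occurs only for handles of index $n-1$. The core of such a handle is a hypersurface, on which the constraint equations have to be solved with prescribed data near the boundary. We cancel the error of an arbitrary extension by rapidly oscillating waves. The idea that such waves act as an effective source comes from general relativity, cf. \cite{CB}, \cite{Bu}, \cite{To}. There the source has non-negative energy. Our observation is that in Riemannian signature it can be completely arbitrary. The boundary data are then restored by a variant of the gluing method of Corvino--Schoen \cite{CoS} and Chru\'sciel--Delay \cite{CD}.

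In Section \ref{sec:handle}, we pass from the core to an exact Einstein metric on a thin handle. We avoid all analysis on thin domains by solving the Einstein equation on a fixed closed manifold, with an unknown divergence-free source term which has to vanish near the handlebody. The uniform estimates then come from Korn's inequality on the \emph{complement} of the handlebody. The gauge is fixed in the manner of DeTurck \cite{D}.

In Section \ref{sec:main}, we combine the two steps and prove the main theorems. We also draw a consequence for closed manifolds and apply the approximation theorem to one of the metrics of \cite{Fr}.

\section{The Einstein operator}\label{sec:prelim}
Throughout, we fix $n\geq4$ and $\lambda\in\bR$, set $m:=n-1$, and call a Riemannian metric $g$ on an $n$-manifold \emph{Einstein} if $\Ric_g=\lambda g$. Metrics are smooth unless stated otherwise.

\begin{definition}
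A \emph{compact domain} in $M$ is a compact submanifold of codimension zero with smooth boundary. An embedded closed disc $D\subset M$ is \emph{attached} to a compact domain $A$ if $D\cap A=\partial D$ and $D$ meets $\partial A$ transversally.
\end{definition}

\subsection{Identities and constraints}
We set
\begin{equation*}
E(g):=\left(\Ric_g-\tfrac12\scal_g\, g+\tfrac{n-2}{2}\lambda g\right)^{\sharp}dv_g .
\end{equation*}
This is a symmetric contravariant tensor density which vanishes exactly if $g$ is Einstein. Its contraction $E(g)\cdot h$ with a symmetric covariant tensor $h$ can be integrated without reference to a metric. Once a background metric is fixed, we use it to identify tensors and tensor densities.

Since $-E$ is the first variation of $\int(\scal_g-(n-2)\lambda)\,dv_g$, the linearization $L_g$ of $E$ at \emph{any} metric $g$ is formally self-adjoint. For compactly supported vector fields $X$, the Bianchi identity reads
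\begin{equation}\label{eq:Bianchi}
\int E(g)\cdot\cL_Xg=0 .
\end{equation}
The naturality of $E$ and the linearization of \eqref{eq:Bianchi} give
\begin{equation}\label{eq:linBianchi}
L_g(\cL_Xg)=\cL_XE(g),\qquad \int\bigl(L_gh\cdot\cL_Xg+E(g)\cdot\cL_Xh\bigr)=0 .
\end{equation}
We write $\sS_gX:=\cL_Xg$, denote by $\sS_g^*=-2\Div_g$ the formal adjoint, and set
\begin{equation*}
P_g:=L_g+\sS_g\sS_g^* .
\end{equation*}

\begin{lemma}
The formally self-adjoint operator $P_g$ is elliptic.
\end{lemma}
\begin{proof}
For a unit covector $\xi$, split the symmetric tensors into $\{\xi\odot\eta\}$ and $S^2(\xi^\perp)$. The symbol of $\sS_g\sS_g^*$ is an automorphism of the first summand and vanishes on the second. The symbol of $L_g$ vanishes on the first summand. On the second, it is $h\mapsto\frac12\bigl(h-(\tr h)\,g|_{\xi^\perp}\bigr)$, which is invertible as $m\neq1$.
\end{proof}

Near a two-sided hypersurface $\Sigma=\{t=0\}$, write $g=dt^2+\gamma_t$. Put $\gamma:=\gamma_0$, $\kappa:=\frac12\dot\gamma_0$ and $\pi:=(\kappa-(\tr\kappa)\gamma)^\sharp$. The pair $(\gamma,\pi)$ determines $\kappa$, and we call it the \emph{data} induced on $\Sigma$. The \emph{constraint map} $\Phi=(\cH,\cM)$ is given by
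\begin{equation*}
\cH(\gamma,\pi):=\scal_\gamma+|\pi|_\gamma^2-\tfrac{1}{m-1}(\tr_\gamma\pi)^2-(n-2)\lambda,\qquad \cM(\gamma,\pi):=\Div_\gamma\pi .
\end{equation*}
By the equations of Gauss, Codazzi and Riccati, we have along $\Sigma$
\begin{equation}\label{eq:GaussCodazzi}
\begin{gathered}
E(g)(\partial_t,\partial_t)=-\tfrac12\cH,\qquad E(g)(\partial_t,\cdot)|_{T\Sigma}=\cM,\\
E(g)|_{T\Sigma\times T\Sigma}=-\tfrac12\bigl(\ddot\gamma_0-(\tr\ddot\gamma_0)\gamma\bigr)+\text{terms in $\gamma$, $\Ric_\gamma$, $\kappa$}.
\end{gathered}
\end{equation}

\subsection{Killing fields}
If $k=\cL_Xg$, then
\begin{equation}\label{eq:second}
\nabla_i\nabla_jX_l=\tfrac12(\nabla_ik_{jl}+\nabla_jk_{il}-\nabla_lk_{ij})+(R*X)_{ijl},
\end{equation}
where $R*X$ is a contraction of $X$ with the curvature tensor. Let $J$ be the pair consisting of $X$ and the skew-symmetric part of $\nabla X$. By \eqref{eq:second}, the equation $\cL_Xg=k$ is equivalent to a system
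\begin{equation}\label{eq:transport}
\widehat\nabla J=\Xi(k,\nabla k),
\end{equation}
where $\widehat\nabla$ is Kostant's connection \cite{Kos} on $TM\oplus\Lambda^2T^*M$ and $\Xi$ is a linear bundle map. In particular, a Killing field on a connected manifold is determined by its $1$-jet at one point.

\begin{definition}
An Einstein metric is \emph{asymmetric} if it has no non-zero Killing field on any open subset.
\end{definition}

For $k=0$, the next lemma is Nomizu's extension theorem \cite{No}. Related unique continuation results can be found in \cite{AH}.

\begin{lemma}\label{le:continuation}
Let $(N,g)$ be a connected Einstein manifold, $1<q<\infty$, and let $k\in L^q_{loc}$ satisfy $L_gk=0$. Then the germs of $W^{1,q}$-solutions $X$ of $\cL_Xg=k$ form a possibly empty covering space of $N$. If $N$ is simply connected or $g$ is asymmetric, every such germ extends to a solution in $W^{1,q}_{loc}(N)$.
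\end{lemma}
\begin{proof}
The metric $g$ is real-analytic in harmonic coordinates \cite{DK}. On a small coordinate ball $B$, solve $\sS_g^*\sS_gY=\sS_g^*k$ with $Y\in W^{1,q}(B)$. By \eqref{eq:linBianchi}, the tensor $k_0:=k-\sS_gY$ satisfies $P_gk_0=0$ and so is real-analytic.

Suppose that $\cL_Zg=k_0$ has a solution near $x\in B$. Integrating \eqref{eq:transport} for $k_0$ along the straight segments starting at $x$ yields a real-analytic section $J$ on $B$. It solves \eqref{eq:transport} near $x$, hence on all of $B$. So every germ of a solution of $\cL_Xg=k$ at a point of $B$ extends uniquely to $B$, which is the first claim. The second follows, since in the asymmetric case the covering has at most one sheet.
\end{proof}

\begin{corollary}\label{co:open}
Let $g_j$ be Einstein metrics on connected manifolds which contain a fixed open ball $B$. If $g_j$ converges in $C^\infty_{loc}(B)$ to an asymmetric metric, then $g_j$ is asymmetric for large $j$.
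\end{corollary}
\begin{proof}
Otherwise, by Lemma \ref{le:continuation} with $k=0$, infinitely many $g_j$ have a Killing field on $B$ whose $1$-jet at the centre has norm one. By \eqref{eq:transport}, a subsequence converges to a non-zero Killing field of the limit.
\end{proof}

\begin{lemma}\label{le:seed}
Any metric on an $n$-manifold can be changed in an arbitrarily small neighbourhood of a given point $x$, by an arbitrarily $C^0$-small amount, so that it becomes Einstein and asymmetric near $x$.
\end{lemma}
\begin{proof}
It suffices to find one asymmetric Einstein $n$-manifold. We can then pull back its metric by a local diffeomorphism whose differential at $x$ is an isometry, and use a cut-off function. By scaling, only the sign of $\lambda$ matters.

Let $n=2l$. The Fermat hypersurfaces of degree $l+1$, $l+2$ and $l+3$ in $\mathbb{CP}^{l+1}$ carry K\"ahler--Einstein metrics with positive, zero and negative Einstein constant, respectively \cite{Ti}, \cite{Y}. They have no holomorphic vector fields \cite{MM} and hence no Killing fields. Being simply connected, they are asymmetric by Lemma \ref{le:continuation}.

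Let $n=2l+1$, and let $(F,g_F)$ be the first of these manifolds, scaled so that $\Ric=(n-2)g_F$. The metrics $dt^2+f(t)^2g_F$ on $(0,1)\times F$ with $f(t)=\sin t$, $t$, $\sinh t$ have constant Ricci curvature of the three possible signs. By Lemma \ref{le:continuation}, the germ of any Killing field extends to a global one, say $u\,\partial_t+Y_t$ with $Y_t$ tangent to $F$. Then $\cL_{Y_t}g_F=-2u(f'/f)g_F$. As $F$ is not a sphere, the conformal field $Y_t$ is a Killing field \cite{YN}. Hence $Y_t=0$, and then $u=0$.
\end{proof}

\subsection{Two analytic tools}
Let $O$ be a bounded Lipschitz domain in Euclidean space, $1<q<\infty$ and $s\in\mathbb Z$. Ne\v cas' inequality, cf. \cite{AG}, states that
\begin{equation}\label{eq:Necas}
\|u\|_{W^{s,q}(O)}\leq C\bigl(\|\nabla u\|_{W^{s-1,q}(O)}+\|u\|_{W^{s-1,q}(O)}\bigr)
\end{equation}
for all $u\in W^{s,q}(O)$. Together with \eqref{eq:second}, it implies Korn's inequality
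\begin{equation}\label{eq:Korn}
\|X\|_{W^{1,q}(O)}\leq C\bigl(\|\cL_Xg\|_{L^q(O)}+\|X\|_{L^q(O)}\bigr).
\end{equation}
We also need the following form of Graves' theorem \cite{Gra}.

\begin{lemma}\label{le:Graves}
Let $\Psi$ be a $C^1$-map from the ball $B_\rho(x_0)$ in a Banach space to another Banach space. Assume that $\|y^*\|\leq c\|D\Psi(x_0)^*y^*\|$ for all $y^*$, that $\|D\Psi(x)-D\Psi(x_0)\|\leq\frac1{4c}$ on the ball, and that $4c\|\Psi(x_0)\|<\rho$. Then $\Psi$ has a zero $x$ with $\|x-x_0\|\leq4c\|\Psi(x_0)\|$.
\end{lemma}
\begin{proof}
By the first assumption, every $y$ has a preimage under $D\Psi(x_0)$ of norm at most $2c\|y\|$. Let $x_{i+1}-x_i$ be such a preimage of $-\Psi(x_i)$. Then $\|\Psi(x_{i+1})\|\leq\frac12\|\Psi(x_i)\|$, and the $x_i$ converge to the desired zero.
\end{proof}

\section{The constraint equations on a disc}\label{sec:constraints}
In this section, $D$ is an $m$-disc attached to a compact domain $A$ in an $n$-manifold $(M,g)$, and $g$ is Einstein and asymmetric on an open neighbourhood $N$ of $A$. Our aim is to change $g$ away from $A$ so that $E(g)$ vanishes at all points of $D$.

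Let $B_r\subset\bR^m$ be the open ball of radius $r$. We identify $D$ with $\overline{B}_6$ in such a way that $D\setminus B_1\subset N$. The induced data $(\gamma,\pi)$ then satisfy $\Phi(\gamma,\pi)=0$ outside $B_1$. Unless indicated otherwise, covariant derivatives, norms and traces on $D$ refer to $\gamma$.

\subsection{Oscillating data}
\begin{definition}
A family of tensor fields $F_\eps$ on $D$, $0<\eps\leq1$, is \emph{two-scale} if $F_\eps(x)=F(x,x/\eps,\eps)$ with $F$ smooth on $D\times(\bR/2\pi\mathbb Z)^m\times[0,1]$. Its \emph{mean} at $x$ is the average of $F(x,\cdot\,,0)$ over the torus.
\end{definition}

\begin{lemma}\label{le:waves}
There are data $(\gamma_\eps,\pi_\eps)$ on $D$, equal to $(\gamma,\pi)$ outside $B_2$, such that
\begin{itemize}
\item[(i)] $\gamma_\eps\to\gamma$ uniformly as $\eps\to0$,
\item[(ii)] $\gamma_\eps$, $\nabla\gamma_\eps$, $\scal_{\gamma_\eps}$, $\pi_\eps$ and $\Div_\gamma\pi_\eps$ are two-scale,
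\item[(iii)] $\Phi(\gamma_\eps,\pi_\eps)$ has mean zero.
\end{itemize}
\end{lemma}
\begin{proof}
Consider the phases $\theta_\alpha:=x^\alpha$ for $\alpha\leq m$, $\theta_{m+1}:=2x^1$ and $\theta_{m+2}:=3x^1$, and put $\nu_\alpha:=\nabla\theta_\alpha/|\nabla\theta_\alpha|$. The bundle $\nu_\alpha^\perp$ is trivial of rank $m-1\geq2$. So there is a smooth symmetric tensor $e_\alpha$ with
\begin{equation*}
|e_\alpha|=1,\qquad\tr e_\alpha=0,\qquad e_\alpha(\nu_\alpha,\cdot)=0 .
\end{equation*}
For functions $a_\alpha,b_\alpha\in C_c^\infty(B_2)$ to be chosen below, set
\begin{gather*}
h_\eps:=\eps\sum_\alpha\frac{2a_\alpha}{|\nabla\theta_\alpha|}\cos(\theta_\alpha/\eps)\,e_\alpha,\qquad\gamma_\eps:=\gamma(\exp(h_\eps)\,\cdot\,,\cdot),\\
\pi_\eps:=\pi+\sum_\alpha b_\alpha\sin(\theta_\alpha/\eps)\,e_\alpha .
\end{gather*}
Then (i) holds. The difference of the Levi-Civita connections of $\gamma_\eps$ and $\gamma$ is the two-scale tensor
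\begin{equation*}
\Gamma^i_{jl}=-\sum_\alpha a_\alpha\sin(\theta_\alpha/\eps)\bigl(\nu_je^i_l+\nu_le^i_j-\nu^ie_{jl}\bigr)_\alpha+O(\eps).
\end{equation*}
As $h_\eps$ is trace-free, both metrics have the same volume form. Thus $\Gamma^i_{il}=0$, and the formula for the change of curvature becomes
\begin{equation}\label{eq:scal}
\scal_{\gamma_\eps}=\gamma_\eps^{jk}(\Ric_\gamma)_{jk}-\nabla_j\nabla_k\gamma_\eps^{jk}+\gamma_\eps^{jk}\,\Gamma^i_{jl}\Gamma^l_{ki},
\end{equation}
where $\gamma_\eps^{jk}$ is the inverse metric. Moreover,
\begin{equation*}
\cM(\gamma_\eps,\pi_\eps)^i=\nabla_j\pi_\eps^{ij}+\Gamma^i_{jl}\pi_\eps^{jl}.
\end{equation*}

Since $e_\alpha(\nu_\alpha,\cdot)=0$, the field $\nabla_k\gamma_\eps^{jk}$ is $\eps$ times a two-scale field. So the middle term in \eqref{eq:scal} is two-scale with mean zero. For the same reason, $\Div_\gamma\pi_\eps$ is two-scale with mean $\Div_\gamma\pi$. This proves (ii).

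Products of two different waves have mean zero. For a single wave, the tensors $\nu_je_{il}$, $\nu_le_{ij}$ and $\nu_ie_{jl}$ are orthonormal, and so the last term in \eqref{eq:scal} has mean $-\frac12\sum a_\alpha^2$. Altogether, the mean of $\Phi(\gamma_\eps,\pi_\eps)$ is
\begin{equation}\label{eq:mean}
\Bigl(\cH(\gamma,\pi)+\tfrac12\sum_\alpha(b_\alpha^2-a_\alpha^2),\ \ \cM(\gamma,\pi)+\tfrac12\sum_\alpha a_\alpha b_\alpha\nu_\alpha\Bigr).
\end{equation}
For $\alpha\leq m$, choose $b_\alpha$ equal to one on $B_1$ and define $a_\alpha$ by $\sum_{\alpha\leq m}a_\alpha\nu_\alpha=-2\cM(\gamma,\pi)$. The function $v:=-\cH(\gamma,\pi)-\frac12\sum_{\alpha\leq m}(b_\alpha^2-a_\alpha^2)$ has compact support in $B_2$. Choose $\chi\in C_c^\infty(B_2)$ equal to one on this support and put
\begin{equation*}
b_{m+1}=b_{m+2}:=\tfrac12(\chi+v),\qquad a_{m+1}=-a_{m+2}:=\tfrac12(\chi-v).
\end{equation*}
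As $\nu_{m+1}=\nu_{m+2}$, the last two waves contribute $(v,0)$ to \eqref{eq:mean}. Hence \eqref{eq:mean} vanishes.
\end{proof}

\begin{remark}
For a spacelike hypersurface in a Lorentzian manifold, $b_\alpha^2-a_\alpha^2$ in \eqref{eq:mean} is replaced by $-b_\alpha^2-a_\alpha^2$. So the argument breaks down there, in accordance with the positive mass theorem.
\end{remark}

\subsection{Exact solutions}
Next, we correct the oscillating data, ignoring the boundary condition for the moment.

\begin{lemma}\label{le:exact}
For small $\eps$, there are smooth solutions $(\gamma'_\eps,\pi'_\eps)$ of $\Phi=0$ on $B_5$ such that, as $\eps\to0$, we have $\gamma'_\eps\to\gamma$ uniformly and $(\gamma'_\eps,\pi'_\eps)\to(\gamma,\pi)$ in $C^\infty_{loc}(B_5\setminus\overline B_2)$.
\end{lemma}
\begin{proof}
For a function $u$ and a vector field $Y$, we make the ansatz
\begin{equation*}
\gamma'_\eps=e^u\gamma_\eps,\qquad(\pi'_\eps)^{ij}=\pi_\eps^{ij}+\nabla^iY^j+\nabla^jY^i-(\Div Y)\gamma^{ij}.
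\end{equation*}
Write $w=(u,Y)$ and $jw=(w,\nabla w)$. After multiplying $\cH$ by $-e^u/(m-1)$, the constraints take the form
\begin{equation}\label{eq:semilinear}
\Delta_\eps w+f_\eps(x,jw)=0,\qquad\Delta_\eps w:=\bigl(\gamma_\eps^{ik}\nabla_i\nabla_ku,\ \gamma^{ik}\nabla_i\nabla_kY\bigr).
\end{equation}
By Lemma \ref{le:waves}, $f_\eps(x,z)=f(x,x/\eps,\eps,z)$ with $f$ smooth and periodic in the second variable, and the mean $\bar f(x,z)$ satisfies $\bar f(x,0)=0$. Put $\beta:=\partial_z\bar f(\cdot,0)$ and $\Delta:=\gamma^{ik}\nabla_i\nabla_k$, and fix $p>m$.

The Dirichlet problem for $\Delta+\beta j$ on $D$ is Fredholm from $W^{2,p}$ to $L^p$. By Aronszajn's unique continuation theorem \cite{Ar}, no non-zero solution of the adjoint equation vanishes on $D\setminus B_5$. So the range has a finite-dimensional complement consisting of sections supported outside $B_5$. Hence there is a bounded operator $R\colon L^p(D)\to W^{2,p}(D)$ with $(\Delta+\beta j)R\phi=\phi$ on $B_5$. For small $\eps$, the operators $R_\eps:=R\bigl(1+(\Delta_\eps-\Delta)R\bigr)^{-1}$ have the same property with $\Delta_\eps$ in place of $\Delta$, and $R_\eps\to R$ in norm. Thus any fixed point of
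\begin{equation*}
G_\eps(w):=R_\eps\bigl(\beta\,jw-f_\eps(\cdot,jw)\bigr)
\end{equation*}
solves \eqref{eq:semilinear} on $B_5$.

There is a constant $C_0$, independent of $\eps$, with $\|G_\eps(w)\|_{W^{2,p}}\leq C_0$ whenever $\|w\|_{C^1}\leq1$. For $\rho\leq1$, the set
\begin{equation*}
\mathcal C_\rho:=\{w:\ \|w\|_{W^{2,p}}\leq C_0,\ \|w\|_{C^1}\leq\rho\}
\end{equation*}
is convex and compact in $C^1(D)$. By this compactness and the Riemann--Lebesgue lemma, $f_{\eps_i}(\cdot,jw_i)-\bar f(\cdot,jw_i)$ tends weakly to zero in $L^p$ whenever $\eps_i\to0$ and $w_i\in\mathcal C_1$. As $R$ is compact as a map into $C^1$, we obtain
\begin{equation*}
\|G_\eps(w)\|_{C^1}\leq\bigl\|R\bigl(\beta\,jw-\bar f(\cdot,jw)\bigr)\bigr\|_{C^1}+o(1)\leq C\rho^2+o(1)
\end{equation*}
uniformly on $\mathcal C_\rho$. So for each small $\rho$ and all sufficiently small $\eps$, the continuous map $G_\eps$ preserves $\mathcal C_\rho$ and has a fixed point by Schauder's theorem.

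We thus get solutions $w_\eps$ with $w_\eps\to0$ in $C^1$. They are smooth on $B_5$ by elliptic regularity. On $B_5\setminus\overline B_2$, equation \eqref{eq:semilinear} does not depend on $\eps$, and interior estimates give $w_\eps\to0$ in $C^\infty_{loc}$.
\end{proof}

\subsection{Restoring the boundary data}
Let $O:=B_4\setminus\overline B_3$ and fix an integer $s>\frac m2+10$. The relation between the cokernel of $D\Phi$ and Killing fields in the next lemma goes back to Moncrief \cite{Mo}.

\begin{lemma}\label{le:onto}
The derivative $D\Phi(\gamma,\pi)\colon H_0^{s+2}(O)\times H_0^{s+1}(O)\to H_0^s(O)$ is surjective.
\end{lemma}
\begin{proof}
The adjoint maps $H^{-s}(O)$ to $H^{-s-2}(O)\times H^{-s-1}(O)$. For a function $u$ and a vector field $X$, it has the form
\begin{equation*}
D\Phi^*(u,X)=\bigl(\nabla^2u-(\Delta u)\gamma+\ell_1(u,X,\nabla X),\ -\tfrac12\cL_X\gamma+\ell_2(u)\bigr)
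\end{equation*}
with linear bundle maps $\ell_1,\ell_2$. Modulo terms of order at most one, the first component determines $\nabla^2u$, and by \eqref{eq:second} the derivative of the second component determines $\nabla^2X$. Applying \eqref{eq:Necas} twice gives
\begin{equation*}
\|(u,X)\|_{H^{-s}}\leq C\bigl(\|D\Phi^*(u,X)\|+\|(u,X)\|_{H^{-s-1}}\bigr).
\end{equation*}
So $D\Phi^*$ has closed range, and the elements of its kernel are smooth. It remains to show that the kernel is trivial.

Let $D\Phi^*(u,X)=0$. Take a small ball $B\subset N$ around a point of $O$, divided into two halves by $B\cap D=\{t=0\}\subset O$. Let $Z$ be a smooth vector field on $B$ which equals $-2u\,\partial_t+X$ along $D$, and let $h$ be a symmetric tensor with compact support in $B$. Since $E(g)=0$ on $B$, the tensor $L_gh$ is divergence-free. By \eqref{eq:GaussCodazzi}, the function $(L_gh)(\partial_t,Z)$ on $D$ is the pairing of $(u,X)$ with the variation of $\Phi$ caused by $h$. Hence
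\begin{equation*}
\int_{\{t>0\}}L_gh\cdot\cL_Zg=-2\int_D(L_gh)(\partial_t,Z)=0 .
\end{equation*}
This says that $k:=1_{\{t>0\}}\cL_Zg$ solves $L_gk=0$ on $B$. By Lemma \ref{le:continuation}, $k=\cL_{Z'}g$ with $Z'\in W^{1,2}_{loc}(B)$. As $g$ is asymmetric, $Z'=0$ on $\{t<0\}$ and $Z'=Z$ on $\{t>0\}$. The two traces of $Z'$ on $B\cap D$ agree, and so $(u,X)=0$ there.
\end{proof}

We can now prove the result announced at the beginning of the section.

\begin{proposition}\label{pro:constraints}
There are metrics $g'$ of class $C^{10}$ on $M$, arbitrarily $C^0$-close to $g$ and equal to $g$ outside a compact subset of $M\setminus A$, such that $E(g')=0$ at every point of $D$.
\end{proposition}
\begin{proof}
With a fixed cut-off function, interpolate between the data $(\gamma'_\eps,\pi'_\eps)$ near $\overline B_3$ and the data $(\gamma,\pi)$ near $D\setminus B_4$. The resulting data converge to $(\gamma,\pi)$ in $C^\infty(\overline O)$. Their image under $\Phi$ has compact support in $O$ and tends to zero in $C^\infty$. By Lemmas \ref{le:onto} and \ref{le:Graves}, this error can be removed for small $\eps$ by a small correction in $H_0^{s+2}(O)\times H_0^{s+1}(O)$, which we extend by zero. We obtain a solution $(\gamma',\pi')$ of $\Phi=0$ on $D$ of class $C^{12}\times C^{11}$, equal to $(\gamma,\pi)$ outside $B_4$, with $\gamma'$ uniformly close to $\gamma$.

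Let $\kappa'$ be the second fundamental form corresponding to $(\gamma',\pi')$, and let $\chi\in C_c^\infty(\bR,[0,1])$ equal one near zero. In normal coordinates along $D$, set
\begin{equation*}
g':=g+\chi(t/\delta)\bigl(\gamma'-\gamma+2t(\kappa'-\kappa)+t^2\Theta\bigr),
\end{equation*}
where $\Theta$ is a symmetric tensor on $D$. By \eqref{eq:GaussCodazzi}, $E(g')(\partial_t,\cdot)$ vanishes on $D$, and the tangential part of $E(g')$ vanishes on $D$ for exactly one choice of $\Theta$. This $\Theta$ is of class $C^{10}$, does not depend on $\delta$, and is zero outside $B_4$. For small $\delta$, the metric $g'$ has the required properties.
\end{proof}

\section{Attaching a handle}\label{sec:handle}
Let $D$ be a $d$-disc, $1\leq d\leq n-1$, attached to a compact domain $A$ in a connected $n$-manifold, and put $K:=A\cup D$. Let $g$ be a metric of class $C^{10}$ which is smooth and Einstein on an open neighbourhood $N$ of $A$. We take $N$ to be the union of $A$ and a thin collar, and we assume:
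\begin{itemize}
\item[(A1)] Either $g$ is asymmetric on $N$, or $d=1$, $g$ is asymmetric on at least one component of $N$, and the components on which it is not are balls.
\item[(A2)] If $d=n-1$, then $E(g)=0$ at every point of $D$.
\end{itemize}
So for $d\leq n-2$ there is no condition along $D\setminus N$. We will approximate $g$ near $K$ by Einstein metrics.

By doubling a connected compact domain which contains $\overline N\cup D$ in its interior and extending the metric, we may assume that the ambient manifold is a closed connected manifold $W$. We abbreviate $T:=E(g)$, $\sS:=\sS_g$ and $P:=P_g$, and fix $p>n$ and $q:=p/(p-1)$. By (A1), $(W,g)$ has no Killing fields. Hence
\begin{equation}\label{eq:noKilling}
\sS^*\sS\colon W^{3,p}\to W^{1,p}\ \text{ is bijective}\qquad\text{and}\qquad\|V\|_{W^{1,2}}\leq C\|\sS V\|_{L^2}.
\end{equation}

\subsection{The complement of the handlebody}
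Let $\Omega:=W\setminus K$. Near a boundary point of $K$, there are coordinates in which $K$ is $\{x_1\leq0\}$, or $\{x_{d+1}=\dots=x_n=0\}$, or the union of these two sets. So $\Omega$ is a finite union of sets which are relatively compact open rectangular boxes in suitable charts. For $j\geq2$, shrink each box about its centre by the factor $1-\frac1j$, and let $\Omega_j$ be the union of the smaller boxes. The $\Omega_j$ increase to $\Omega$, and $W\setminus\overline\Omega_j$ is a neighbourhood of $K$.

\begin{lemma}\label{le:uniform}
Korn's inequality \eqref{eq:Korn} holds on $\Omega_j$ with a constant independent of $j$. If $X_j\in W^{1,q}(\Omega_j)$ have bounded norms, then there is $X\in W^{1,q}(\Omega)$ such that, along a subsequence, $1_{\Omega_j}X_j\to X$ strongly and $1_{\Omega_j}\nabla X_j\to\nabla X$ weakly in $L^q(\Omega)$.
\end{lemma}
\begin{proof}
By scaling, the inequalities of Korn and Sobolev hold with uniform constants on each of the finitely many boxes. Summing up proves the first claim and shows that $1_{\Omega_j}X_j$ is bounded in $L^r$ for some $r>q$. The second claim follows from this bound and Rellich's theorem on compact subsets of $\Omega$.
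\end{proof}

For $d=n-1$, a vector field in $W^{1,q}(\Omega)$ may jump across $D$. Condition (A2) allows us to integrate by parts nevertheless.

\begin{lemma}\label{le:parts}
Let $X\in W^{1,q}(\Omega)$. For all smooth vector fields $Y$ and all symmetric $C^1$-tensors $h$ on $W$, we have
\begin{itemize}
\item[(a)] $\int_\Omega T\cdot\cL_Xg=0$,
\item[(b)] $\int_\Omega\bigl(\cL_YT\cdot\cL_Xg+T\cdot\cL_X\cL_Yg\bigr)=0$,
\item[(c)] $\int_\Omega\bigl(T\cdot\cL_Xh+\cL_XT\cdot h\bigr)=0$.
\end{itemize}
\end{lemma}
\begin{proof}
For smooth $X$ on $W$, these are \eqref{eq:Bianchi}, \eqref{eq:linBianchi} with $h=\cL_Yg$, and the divergence theorem. By density, they hold for $X\in W^{1,q}(W)$. As $T=0$ on $N$, we may assume in the general case that $X$ vanishes near $A$.

If $d\leq n-2$, then $D$ has vanishing $(n-1)$-dimensional measure, and so $X\in W^{1,q}(W)$.

If $d=n-1$, let $t$ be the signed distance from $D$. By (A2), $T=tT_1$ near $D$ with $T_1$ of class $C^1$, and $\Div T=0$ gives $T_1(dt,\cdot)=0$ on $D$. Thus both $T$ and $(\cL_YT)(dt,\cdot)$ are $O(|t|)$. Apply the three identities to $\chi_\delta X$, where $\chi_\delta$ is a function of the distance from $D$ which vanishes near $D$, equals one at distance at least $\delta$, and satisfies $|d\chi_\delta|\leq2/\delta$. The terms containing $d\chi_\delta$ are bounded by $C\int_{\{|t|<\delta\}}|X|$ and so disappear as $\delta\to0$.
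\end{proof}

\subsection{The linear problem}
The following lemma says that the limit of our linearized problems has no cokernel.

\begin{lemma}\label{le:cokernel}
Let $k\in L^q(W)$ and $X\in W^{1,q}(\Omega)$ satisfy $k=\cL_Xg$ on $\Omega$ and
\begin{equation}\label{eq:cokernel}
\int_Wk\cdot Ph+\int_\Omega T\cdot\cL_Xh=0\qquad\text{for all }h\in W^{2,p}(W).
\end{equation}
Then $k=0$ and $X=0$.
\end{lemma}
\begin{proof}
First take $h=\sS Y$ with $Y$ smooth. By \eqref{eq:linBianchi}, $P\sS Y=\cL_YT+\sS\sS^*\sS Y$, and $\cL_YT$ vanishes almost everywhere on $K$. So Lemma \ref{le:parts} (b) yields $\int_Wk\cdot\sS\sS^*\sS Y=0$. By \eqref{eq:noKilling}, this means that $\sS^*k=0$. Moreover, by Lemma \ref{le:parts} (c), equation \eqref{eq:cokernel} says that $Pk=1_\Omega\cL_XT\in L^q$. Hence $k\in W^{2,q}(W)$, and $L_gk=0$ on $N$.

Next, we extend $X$ over $N$. Every component $N_0$ of $N$ meets $\Omega$. By Lemma \ref{le:continuation} and (A1), a germ of $X$ in $N_0\cap\Omega$ extends to a solution of $\cL_Xg=k$ on $N_0$. The extension agrees with $X$ on all of $N_0\cap\Omega$. Indeed, if $g$ is asymmetric on $N_0$, local solutions are unique. Otherwise $N_0\cap\Omega$ is a spherical shell with at most two arcs removed, which is connected.

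If $d\leq n-2$, it follows that $X\in W^{1,q}(W)$. Let $d=n-1$. On both sides of $D$, the pair $J$ associated with $X$ solves \eqref{eq:transport}, whose right hand side lies in $W^{1,q}(W)$. So near interior points of $D$, the section $J$ is of class $W^{2,q}$ up to $D$ from either side. Its two traces $J_\pm$ solve the tangential part of \eqref{eq:transport} with the same right hand side. Thus $J_+-J_-$ is $\widehat\nabla$-parallel along the interior of $D$. It vanishes in $N$, hence everywhere, and again $X\in W^{1,q}(W)$.

Now $k=\sS X$ holds on all of $W$. So $\sS^*\sS X=0$, and \eqref{eq:noKilling} gives $X=0$ and $k=0$.
\end{proof}

Consider the Banach spaces
\begin{equation*}
\mathcal X_j:=W^{2,p}(W)\times L^p(\Omega_j),\qquad\mathcal Y_j:=L^p(W)\times W^{1,q}(\Omega_j)^* .
\end{equation*}
An element of $\mathcal X_j$ consists of a symmetric covariant tensor and a symmetric contravariant tensor density, which we extend by zero to $W$. An element of $\mathcal Y_j$ consists of such a density and a functional on vector fields. Define $\Lambda_j\colon\mathcal X_j\to\mathcal Y_j$ by
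\begin{equation*}
\Lambda_j(h,\sigma):=\Bigl(Ph-\sigma,\ \ X\mapsto\int_{\Omega_j}\bigl(\sigma\cdot\cL_Xg+T\cdot\cL_Xh\bigr)\Bigr).
\end{equation*}

\begin{lemma}\label{le:estimate}
There is $c>0$ such that $\|y^*\|\leq c\|\Lambda_j^*y^*\|$ for all large $j$ and all $y^*\in\mathcal Y_j^*$.
\end{lemma}
\begin{proof}
We have $\mathcal Y_j^*=L^q(W)\times W^{1,q}(\Omega_j)$ and
\begin{equation*}
\Lambda_j^*(k,X)=\bigl(Pk+\mu_j(X),\ (\cL_Xg-k)|_{\Omega_j}\bigr)\in W^{-2,q}(W)\times L^q(\Omega_j),
\end{equation*}
where $\mu_j(X)$ is the functional $h\mapsto\int_{\Omega_j}T\cdot\cL_Xh$. Suppose that, along a subsequence, there are $(k_j,X_j)$ of norm one with $\|\Lambda_j^*(k_j,X_j)\|\to0$.

The $\mu_j(X_j)$ are bounded in $W^{-1,q}(W)$, so we may assume that $Pk_j$ converges in $W^{-2,q}$. By the elliptic estimate
\begin{equation*}
\|k\|_{L^q}\leq C\bigl(\|Pk\|_{W^{-2,q}}+\|k\|_{W^{-1,q}}\bigr),
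\end{equation*}
we may also assume that $k_j\to k$ in $L^q(W)$, and that $X_j\to X$ in the sense of Lemma \ref{le:uniform}. The limit $(k,X)$ satisfies the hypotheses of Lemma \ref{le:cokernel} and so vanishes. Thus $k_j\to0$ in $L^q(W)$, and the $L^q(\Omega_j)$-norms of $X_j$ and $\cL_{X_j}g$ tend to zero. By the uniform Korn inequality, this contradicts the normalization.
\end{proof}

\subsection{The non-linear problem}
\begin{proposition}\label{pro:handle}
Assume (A1) and (A2). Then there are open neighbourhoods $U_j$ of $A\cup D$ and smooth Einstein metrics $g_j$ on $U_j$ such that $\sup_{U_j}|g_j-g|_g\to0$ and $g_j\to g$ in $C^\infty(A)$.
\end{proposition}
\begin{proof}
We may enlarge $A$ slightly inside $N$ and shorten $D$ accordingly. So it suffices to obtain smooth convergence on compact subsets of the interior of $A$.

Choose smooth metrics $\tilde g_j$ on $W$ which agree with $g$ near $A$ and converge to $g$ in $C^{10}$, and put $\sS_j:=\sS_{\tilde g_j}$. For $(h,\tau)\in\mathcal X_j$ with $h$ small, we define
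\begin{equation*}
\Psi_j(h,\tau):=\Bigl(E(\tilde g_j+h)+\sS_j\sS_j^*h-\tau,\ \ X\mapsto\int_{\Omega_j}\tau\cdot\cL_X(\tilde g_j+h)\Bigr)\in\mathcal Y_j,
\end{equation*}
where $\sS_j\sS_j^*h$ is turned into a density by means of $\tilde g_j$. Since $W^{2,p}\subset C^1$, the $\Psi_j$ are of class $C^1$ on balls of a fixed radius around $x_j:=(0,1_{\Omega_j}T)$, and their derivatives are Lipschitz there, uniformly in $j$. Furthermore, $\|D\Psi_j(x_j)-\Lambda_j\|\to0$.

We claim that $\|\Psi_j(x_j)\|\to0$. The first component tends to $1_KT=0$ in $L^p$. If the second did not tend to zero, there would be $X_j\in W^{1,q}(\Omega_j)$ of norm one such that $\int_{\Omega_j}T\cdot\cL_{X_j}g$ stays away from zero along a subsequence. This is impossible by Lemma \ref{le:uniform} and Lemma \ref{le:parts} (a).

So Lemmas \ref{le:estimate} and \ref{le:Graves} provide, for large $j$, zeros $(h_j,\tau_j)$ of $\Psi_j$ with $h_j\to0$ in $W^{2,p}$. Put $g_j:=\tilde g_j+h_j$ and $V_j:=\sS_j^*h_j\in W^{1,p}(W)$. Then
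\begin{equation}\label{eq:source}
E(g_j)+\sS_jV_j=\tau_j .
\end{equation}
We pair this equation with $\cL_{V_j}g_j$ and integrate over $W$. The first term gives zero by \eqref{eq:Bianchi}, which extends by continuity to metrics in $W^{2,p}$ and vector fields in $W^{1,q}$. The right hand side gives zero because the second component of $\Psi_j$ vanishes. Hence
\begin{equation*}
\langle\cL_{V_j}\tilde g_j,\cL_{V_j}g_j\rangle_{L^2(\tilde g_j)}=0 .
\end{equation*}
Both $\tilde g_j$ and $g_j$ tend to $g$ in $C^1$, so $\|\sS V_j\|_{L^2}^2\leq o(1)\|V_j\|^2_{W^{1,2}}$. By \eqref{eq:noKilling}, $V_j=0$ for large $j$.

Consequently, $E(g_j)=\tau_j$ vanishes on $U_j:=W\setminus\overline\Omega_j$. On $U_j$, equation \eqref{eq:source} is a quasilinear elliptic system with smooth coefficients for $h_j$, and so $g_j$ is smooth there. On the interior of $A$, this system does not depend on $j$, and interior estimates give $h_j\to0$ in $C^\infty_{loc}$. Finally, we shrink $U_j$ so that it lies in the original manifold.
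\end{proof}

\section{Einstein metrics on open manifolds}\label{sec:main}
\subsection{The approximation theorem}
Combining the last two sections, we obtain our first main result.

\begin{thm}\label{th:Runge}
Let $(M,g_0)$ be an open Riemannian manifold of dimension $n\geq4$, and let $A\subset M$ be a possibly empty compact domain such that no component of $M\setminus A$ is relatively compact. Assume that $\Ric_{g_0}=\lambda g_0$ near $A$, and that every component of $A$ is a closed ball or has a neighbourhood on which $g_0$ is asymmetric.

Then for all $\eps>0$ and $l\in\mathbb N$, there are an embedding $f\colon M\to M$, equal to the identity on $A$, and a metric $g$ on $f(M)$ with $\Ric_g=\lambda g$ such that
\begin{equation*}
|g-g_0|_{g_0}<\eps\ \text{ on }f(M),\qquad\|g-g_0\|_{C^l(A)}<\eps .
\end{equation*}
On each compact set, $f$ agrees with a compactly supported diffeomorphism of $M$. In particular, $f^*g$ is an Einstein metric on all of $M$ which approximates $g_0$ on $A$.
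\end{thm}
\begin{proof}
We may assume that $\eps<1$. Whenever we apply Proposition \ref{pro:handle}, we patch the resulting metric with the previous smooth metric by a cut-off function. This gives a smooth metric on $M$ which is Einstein near the domain and the disc, and uniformly close to the previous one.

We first reduce to the case that $g_0$ is asymmetric near all of $A$. Let $A'$ be a ball component of $A$. By Lemma \ref{le:seed}, we can make the metric Einstein and asymmetric near a small closed ball in $M\setminus A$ close to $A'$. Join this ball to $A'$ by an arc and apply Proposition \ref{pro:handle}. By Corollary \ref{co:open}, we get a metric which is Einstein and asymmetric near the union of the two balls and the arc, and the components which were asymmetric before remain so. Replace $A'$ by a thin regular neighbourhood of this union, which preserves the hypothesis on the complement. Repeating this for all ball components gives the reduction.

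By the hypothesis on $M\setminus A$, there is a proper Morse function on $M\setminus\operatorname{int}A$ with values in $[0,\infty)$, regular zero set $\partial A$, distinct critical values and no local maxima, cf. \cite{Ph}, \cite{EM}. So $M$ is exhausted by compact domains $A=M_0\subset M_1\subset\cdots$, where $M_{i+1}$ arises from $M_i$ by adding a collar and at most one handle of index at most $n-1$. Let $D_i$ be the core of this handle, or the empty set if there is none. For every neighbourhood of $M_i\cup D_i$, there is a compactly supported diffeomorphism of $M$ which fixes $M_i$ pointwise and maps $M_{i+1}$ into this neighbourhood.

Starting with $g_0$ and $\phi_0:=\mathrm{id}$, we construct metrics $g_i$ and compactly supported diffeomorphisms $\phi_i$ of $M$ such that
\begin{itemize}
\item[(i)] $g_i$ is Einstein and asymmetric near $A_i:=\phi_i(M_i)$,
\item[(ii)] $\phi_{i+1}=\phi_i$ on $M_i$,
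\item[(iii)] $\sup_M|g_{i+1}-g_i|_{g_0}+\|g_{i+1}-g_i\|_{C^{l+i}(A_i)}<2^{-i-2}\eps$.
\end{itemize}
Assume that $g_i$ and $\phi_i$ are given, and put $D:=\phi_i(D_i)$. If $D$ is empty, let $g_{i+1}:=g_i$. If $D$ is a point, use Lemma \ref{le:seed}. If $1\leq\dim D\leq n-2$, use Proposition \ref{pro:handle}. If $\dim D=n-1$, first use Proposition \ref{pro:constraints} to achieve (A2) and then Proposition \ref{pro:handle}. In each case, we get a metric $g_{i+1}$ which satisfies (iii) and is Einstein on a neighbourhood $U$ of $A_i\cup D$. By Corollary \ref{co:open}, we may assume that it is asymmetric on $U$. Now set $\phi_{i+1}:=\phi_i\circ\psi$, where $\psi$ is a compactly supported diffeomorphism which fixes $M_i$ pointwise and maps $M_{i+1}$ into $\phi_i^{-1}(U)$.

By (ii), $f:=\lim\phi_i$ is an embedding whose image is the union of the interiors of the $A_i$. By (iii), the $g_i$ converge in $C^\infty_{loc}(f(M))$ to a Riemannian metric $g$ which satisfies the two estimates. It is Einstein by (i).
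\end{proof}

\subsection{Existence results and examples}
We can now answer the question from the introduction.

\begin{thm}\label{th:existence}
Let $M$ be an open manifold of dimension $n\geq4$ and let $\lambda\in\bR$. Then $M$ carries a Riemannian metric $g$ with $\Ric_g=\lambda g$ and restricted holonomy group $\mathrm{SO}(n)$. In particular, $M$ carries a Ricci-flat metric.
\end{thm}
\begin{proof}
Let $A\subset M$ be a closed coordinate ball. We choose a metric $g_0$ on $M$ which is Einstein with invertible curvature operator near $A$. For $\lambda\neq0$, take constant sectional curvature near $A$. For $\lambda=0$, take a piece of the Kasner metric $dt^2+\sum_{i=1}^{n-1}t^{2p_i}dx_i^2$ with
\begin{equation*}
p_1=\tfrac{3-n}{n-1},\qquad p_2=\dots=p_{n-1}=\tfrac2{n-1}.
\end{equation*}
It is Ricci-flat as $\sum p_i=\sum p_i^2=1$, and its curvature operator is diagonal with the non-zero entries $-p_ip_j/t^2$ and $p_i(1-p_i)/t^2$.

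Theorem \ref{th:Runge} with $l=2$ gives an Einstein metric on $M$ whose curvature operator is invertible on $A$. By the theorem of Ambrose and Singer, its holonomy algebra is $\mathfrak{so}(n)$.
\end{proof}

For compact manifolds, this has the following consequences.

\begin{corollary}\label{co:compact}
Let $M$ be a compact connected manifold of dimension $n\geq4$ and let $\lambda\in\bR$.
\begin{itemize}
\item[(a)] If $\partial M\neq\emptyset$, then $M$ carries a metric with $\Ric_g=\lambda g$ which is smooth up to the boundary.
\item[(b)] If $M$ is closed, then for every metric $g_0$ and every $\eps>0$, there is a metric $g$ on $M$ with $|g-g_0|_{g_0}<\eps$ which satisfies $\Ric_g=\lambda g$ outside an embedded closed ball of $g_0$-volume less than $\eps$.
\end{itemize}
\end{corollary}
\begin{proof}
For (a), attach an open collar to $M$ and apply Theorem \ref{th:existence}.

For (b), use Vitali's covering theorem to find finitely many disjoint closed geodesic balls of arbitrarily small radii whose union $A$ has a complement of volume less than $\eps$. After a $C^0$-small change, $g_0$ has constant curvature $\lambda/(n-1)$ near $A$. Choose an open coordinate ball $B$ with centre $x$ whose closure is disjoint from $A$, and apply Theorem \ref{th:Runge} to $M\setminus\{x\}$. On $M\setminus B$, the embedding $f$ agrees with a diffeomorphism $\phi$ of $M$. So we have an Einstein metric close to $g_0$ on a neighbourhood of $M\setminus\phi(B)$, and we patch it with $g_0$ inside $\phi(B)$. The ball $\phi(\overline B)$ is disjoint from $A$ and so has volume less than $\eps$.
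\end{proof}

\begin{remark}
\begin{itemize}
\item The metrics in Theorem \ref{th:existence} cannot be complete if $\lambda>0$, by Myers' theorem. If $\lambda=0$, they cannot be complete on a manifold with at least three ends, by the splitting theorem. Our method does not decide whether completeness can be achieved for $\lambda<0$.
\item The ball in Corollary \ref{co:compact} (b) cannot be omitted, as there are closed four-manifolds without any Einstein metric \cite{Be}. In this sense, all obstructions to Einstein metrics on a closed manifold are concentrated in the top-dimensional cell.
\item Local Killing fields can produce a cokernel in Lemma \ref{le:cokernel}. We do not know whether Theorem \ref{th:Runge} holds without the hypothesis on the components of $A$.
\end{itemize}
\end{remark}

\begin{example}
Let $\mathrm H_7$ be the seven-dimensional Heisenberg group with its standard left-invariant coframe $e^1,\dots,e^7$. In \cite[Example 5.4]{Fr}, the Hitchin flow yields the metric
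\begin{equation*}
\left(\tfrac52t+1\right)^{\frac25}\sum_{i=1}^6e^i\otimes e^i+\left(\tfrac52t+1\right)^{-\frac65}e^7\otimes e^7+dt^2
\end{equation*}
with holonomy $\mathrm{SU}(4)$ on $\mathrm H_7\times(-\frac25,\infty)\cong\bR^8$. Take a closed ball of any size in this space and embed it into an arbitrary open eight-manifold $M$. By Theorem \ref{th:Runge}, the metric on the ball is a smooth limit of Ricci-flat metrics defined on all of $M$. For instance, $M$ may be $\mathbb{CP}^4$ with a point removed, which is not spin and so has no metric with holonomy contained in $\mathrm{Spin}(7)$.
\end{example}

\end{document}
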